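\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qn}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Thtop}{\Theta^{\mathrm{top}}}
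\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}

\title[On primary splittings of rational homology spheres]
{On primary splittings of rational homology spheres in the topological category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rational homology three-sphere splits if it is rational homology cobordant to a
connected sum of manifolds whose first homology groups have prime power order. Kim and
Livingston showed that smooth splittings need not exist, and conjectured that
topological splittings always do. We disprove this conjecture: if $n\neq 6$ has two
distinct prime factors, then no nonzero multiple of the lens space $L(n,1)$ splits
topologically. We also prove that the quotient of the topological rational homology
cobordism group by the split classes contains $\Z^\infty\oplus(\Z/2)^\infty$. The
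obstruction is the failure of Casson--Gordon signatures to be additive on characters of
coprime orders.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{topological rational homology cobordism group} $\Thtop_\Q$ consists of oriented
rational homology $3$-spheres under connected sum, where $M$ and $M'$ are identified if
$M\#-M'$ bounds a compact topological $4$-manifold with the rational homology of a ball.
Replacing $\Q$ by $\Z[1/p]$ for a prime $p$ gives a group $\Thtop_{\Z[1/p]}$, whose
elements are represented by manifolds with first homology a finite $p$-group. These groups
come with a natural homomorphism
\[
\Psi\colon\bigoplus_{p\text{ prime}}\Thtop_{\Z[1/p]}\longrightarrow\Thtop_\Q .
\]
We say that $M$ \emph{splits} if its class lies in the image of $\Psi$. In other words,
$M$ is topologically rational homology cobordant to a connected sum of manifolds, each of
which has first homology of prime power order.

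On the level of algebra there is no obstruction to splitting, since the linking form of
$M$ is the orthogonal sum of its primary parts. In \cite{KL14}, Kim and Livingston used
Heegaard Floer correction terms to show that the smooth version of $\Psi$ is nevertheless
not surjective, and that its cokernel is infinitely generated. Their basic examples are the
lens spaces $L(pq,1)$, where $p$ and $q$ are distinct primes. Further smooth results on
lens spaces were obtained by Aceto, Celoria and Park \cite{ACP20}. Kim and Livingston also
found manifolds which split topologically but not smoothly, and they conjectured that a
splitting always exists in the topological category.

In this article, we show that the conjecture is false. In particular, we will:
\begin{itemize}
\item obstruct topological splittings by comparing the Casson--Gordon signatures of three
characters $\alpha$, $\beta$ and $\alpha\beta$ of coprime prime power orders and their
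product (Theorem~\ref{thm:obstruction});
\item establish the two signature estimates on which this comparison rests
(Theorems~\ref{thm:flat} and \ref{thm:primepower});
\item and apply the obstruction to lens spaces, to amphichiral manifolds, and to knots.
\end{itemize}

Our main result is the following.

\begin{thm}\label{thm:lens}
Let $n\neq 6$ be a positive integer with at least two distinct prime factors. Then no
nonzero multiple of $L(n,1)$ splits. Moreover, the lens spaces $L(pq,1)$, for primes
$p<q$ with $pq\neq 6$, are linearly independent in the cokernel of $\Psi$.
\end{thm}

\begin{rem}
If $n$ is a prime power, then $L(n,1)$ splits by definition. Thus Theorem~\ref{thm:lens}
decides which of the lens spaces $L(n,1)$ split, with the single exception of $L(6,1)$.
Our obstruction does not settle that case; see Example~\ref{exmp:small}.
\end{rem}

The cokernel also has plenty of torsion.

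\begin{thm}\label{thm:torsion}
For each pair of primes $p<q$ congruent to $1$ modulo $4$, there is a $3$-manifold
$M_{p,q}$ with $H_1(M_{p,q};\Z)\cong\Z/pq$ which admits an orientation-reversing
homeomorphism, such that no nonempty sum of distinct manifolds $M_{p,q}$ splits.
Consequently, the cokernel of $\Psi$ contains $\Z^\infty\oplus(\Z/2)^\infty$.
\end{thm}

Passing to double branched covers gives a statement about knots.

\begin{cor}\label{cor:knots}
The torus knots $T_{2,pq}$, for odd primes $p<q$, are linearly independent in the quotient
of the topological concordance group by the subgroup generated by all knots of prime power
determinant.
\end{cor}

\subsection{Obstructing splittings in the topological category}\label{subsec:obstruction}
A \emph{character} of a space is a homomorphism from its fundamental group to $U(1)$ with
finite image, and a \emph{$p$-character} is one whose order is a power of $p$. Given a
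character $\chi$ of a rational homology sphere $M$, we write $\sigma(M,\chi)$ for the
Casson--Gordon signature, and we set
\[
\nu(M,\chi)=\begin{cases}
\dim_\C H_1(M;\C_\chi)+1&\text{if }\chi\neq1,\\
0&\text{if }\chi=1.
\end{cases}
\]
Here $\C_\chi$ is the local system determined by $\chi$. We will obstruct the following
weak form of splitting, which only asks that two given primes be separated.

\begin{defn}
Let $p$ and $q$ be distinct primes. A rational homology sphere is \emph{$(p,q)$-split} if
its class in $\Thtop_\Q$ equals that of a connected sum $M_1\#M_2$, where
$q\nmid|H_1(M_1;\Z)|$ and $p\nmid|H_1(M_2;\Z)|$.
\end{defn}

The $(p,q)$-split classes form a subgroup of $\Thtop_\Q$. It contains every $M$ such that
$|H_1(M;\Z)|$ is not divisible by $pq$, and hence it contains the image of $\Psi$.

\begin{thm}\label{thm:obstruction}
Suppose that $N$ is $(p,q)$-split. Then there is a subgroup $K\subset H_1(N;\Z)$, on which
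the linking form vanishes, such that
\[
|\sigma(N,\alpha\beta)-\sigma(N,\alpha)-\sigma(N,\beta)|
\le\nu(N,\alpha\beta)+\nu(N,\alpha)+\nu(N,\beta)
\]
for every $p$-character $\alpha$ and every $q$-character $\beta$ of $N$ that are trivial
on $K$.
\end{thm}

\begin{rem}
The inequality involves $N$ alone. This is essential, because nothing is known about $M_1$
and $M_2$ beyond the primes dividing the orders of their homology groups. Their signatures
and twisted Betti numbers may be arbitrarily large, and all of them have to cancel in the
proof.
\end{rem}

\subsection{Two estimates on Casson--Gordon signatures}\label{subsec:estimates}
If $W$ is a rational homology ball and $\pi_1(\partial W)\to\pi_1(W)$ is surjective, then
$|\sigma(\partial W,\chi)|\le\nu(\partial W,\chi)$ for every character $\chi$ of $W$. This
is the ribbon argument of Casson and Gordon \cite{CG78,CG86}; see \cite{GL11,AGL18} for
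variants. We cannot assume surjectivity, and the character $\alpha\beta$ in
Theorem~\ref{thm:obstruction} does not have prime power order, so the usual reduction
modulo a prime is not available either. In the smooth category, and under additional
homological hypotheses, Fintushel and Stern \cite{FS87}, Mati\'c \cite{Mat88} and Ruberman
\cite{Rub88} handled characters of arbitrary order using gauge theory. We need the
following topological version, which we prove by adapting their method.

\begin{thm}\label{thm:flat}
Let $W$ be a compact oriented topological $4$-manifold with $b_1(W)=b^+(W)=0$ whose
boundary is a rational homology sphere $M$. Then $\sigma(M,\chi)\ge-\nu(M,\chi)$ for every
character $\chi$ of $W$. In particular, if $W$ is a rational homology ball, then
$|\sigma(M,\chi)|\le\nu(M,\chi)$.
\end{thm}

Gauge theory can say something about topological manifolds here because only flat
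connections are involved. We make a closed manifold containing $W$ smooth by stabilizing
it outside $W$. We then modify the anti-self-duality equation so that it ignores the new
positive classes, and check that the modification creates no solutions near the flat ones.

Applied to the boundary $N\#-M_1\#-M_2$, Theorem~\ref{thm:flat} produces error terms coming
from $M_1$ and $M_2$. The second estimate produces the same terms with the opposite sign.

\begin{thm}\label{thm:primepower}
Let $W$ be a topological rational homology ball with $\partial W=N\#N'$, and let $\alpha$
be a $p$-character of $N$ that extends over $W$. Then $\alpha$ extends to a $p$-character
$\tilde\alpha$ of $W$ such that
\[
|\sigma(\partial W,\tilde\alpha)|+\nu(\partial W,\tilde\alpha)\le 2\nu(N,\alpha).
\]
\end{thm}

\subsection{Questions}
The first question concerns the case left open by Theorem~\ref{thm:lens}.

\begin{qn}
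Does $L(6,1)$, or some nonzero multiple of it, split topologically?
\end{qn}

Our proof controls the twisted homology of the unknown summands only at characters of prime
power order. For this reason it does not apply when the summands may involve two primes.

\begin{qn}
Is there an integer $k$ such that $\Thtop_\Q$ is generated by manifolds $M$ for which
$|H_1(M;\Z)|$ has at most $k$ distinct prime factors?
\end{qn}

Finally, the smooth version of $\Psi$ has infinitely generated kernel (see \cite{KL14}), and
our results say nothing about the kernel in the topological category.

\begin{qn}
Is $\Psi$ injective?
\end{qn}

\subsection*{Organization}
Section~\ref{sec:background} collects the facts we use about Casson--Gordon signatures and
$4$-manifolds. In Section~\ref{sec:calculations}, we deduce Theorems~\ref{thm:lens} and
\ref{thm:torsion} and Corollary~\ref{cor:knots} from Theorem~\ref{thm:obstruction}.
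Section~\ref{sec:flat} contains the gauge theory and the proof of Theorem~\ref{thm:flat}.
In Section~\ref{sec:primepower}, we prove Theorem~\ref{thm:primepower} and combine the two
estimates to obtain Theorem~\ref{thm:obstruction}.

\section{Background on Casson--Gordon signatures and $4$-manifolds}\label{sec:background}

Manifolds are compact, connected and oriented unless we say otherwise. We write $e(X)$ for
the Euler characteristic of $X$.

\subsection{Casson--Gordon signatures}
A character $\chi$ of a topological $4$-manifold $X$ determines a hermitian intersection
form on $H^2(X,\partial X;\C_\chi)$. We denote its signature by $\sign_\chi(X)$, and the
largest dimension of a positive definite subspace by $b^+(X;\chi)$. If $X$ is closed, then
$\sign_\chi(X)=\sign(X)$. Indeed, both sides are bordism invariants, and a multiple of
$(X,\chi)$ is bordant to a manifold with trivial character.

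Given a character $\chi$ of a closed $3$-manifold $M$, some disjoint union of $r>0$ copies
of $(M,\chi)$ bounds a pair $(X,\chi)$. Following \cite{CG78}, up to an overall sign, we
define
\[
\sigma(M,\chi)=\tfrac1r\bigl(\sign_\chi(X)-\sign(X)\bigr).
\]
By Novikov additivity this does not depend on $X$, which is allowed to be topological. We
have $\sigma(M,1)=0$ and $\sigma(-M,\chi)=-\sigma(M,\chi)$.

\begin{lem}\label{lem:additive}
Both $\sigma$ and $\nu$ are additive under connected sum of rational homology spheres with
characters.
\end{lem}

\begin{proof}
For $\sigma$, use the cobordism from the disjoint union to the connected sum given by a
$1$-handle. For $\nu$, note that $\nu=\dim H_1-\dim H_0+1$ with coefficients in $\C_\chi$,
and apply the Mayer--Vietoris sequence.
\end{proof}

For $x\in\R/\Z$, represented by a number in $[0,1)$, put $B(x)=x(1-x)$. The lens space
$L(n,1)$ is $\pm n$-surgery on the unknot. A meridian $\mu$ generates its first homology
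and has self-linking $\pm1/n$. The surgery formula of Casson and Gordon specializes as
follows.

\begin{lem}[{\cite[Lemma 3.1]{CG78}}]\label{lem:lens}
For one of the two orientations of $L(n,1)$, the character with $\chi(\mu)=e^{2\pi ix}$
satisfies
\[
\sigma(L(n,1),\chi)=2nB(x)-\nu(L(n,1),\chi).
\]
Here $\nu(L(n,1),\chi)=1$ whenever $x\neq0$, since the fundamental group is finite.
\end{lem}

We also need the standard satellite formula; compare \cite{Lit84}. Let $c$ be a knot in
$M$, and let $J$ be a knot in $S^3$ with Levine--Tristram signature function $\sigma_J$.
Form $M'$ by replacing a tubular neighborhood of $c$ with the exterior of $J$, gluing the
longitude of $J$ to the meridian of $c$. Then $H_1(M';\Z)\cong H_1(M;\Z)$, with the
meridian of $J$ corresponding to $c$.

\begin{lem}\label{lem:satellite}
If $\chi(c)\neq1$, then $\sigma(M',\chi)=\sigma(M,\chi)+\sigma_J(\chi(c))$, for a suitable
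sign convention for $\sigma_J$.
\end{lem}

\begin{proof}
Glue $M\times I$ to $S^3_0(J)\times I$ by identifying the neighborhood of $c$ with the
surgery solid torus. This gives a cobordism from $M\sqcup S^3_0(J)$ to $M'$. By the
Mayer--Vietoris sequence, its second homology comes from the boundary, both with ordinary
and with twisted coefficients. Hence both signatures vanish. The invariant of $S^3_0(J)$ is
$\sigma_J(\chi(c))$ by \cite[Lemma 3.1]{CG78}.
\end{proof}

\subsection{Linking forms, smoothings and almost complex structures}
We will use the following three well-known results.

\begin{lem}[\cite{CG86}]\label{lem:isotropic}
If $W$ is a rational homology ball, then the linking form of $\partial W$ vanishes on the
kernel of $H_1(\partial W;\Z)\to H_1(W;\Z)$.
\end{lem}

\begin{thm}[{\cite[Section 8.6]{FQ90}}]\label{thm:smoothing}
A closed topological $4$-manifold with vanishing Kirby--Siebenmann invariant admits a smooth
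structure after connected sum with sufficiently many copies of $S^2\times S^2$.
\end{thm}

\begin{thm}[{Wu; see \cite[Section 1.4]{GS99}}]\label{thm:wu}
A closed smooth $4$-manifold $Z$ admits an almost complex structure inducing its
orientation if $w_2(Z)$ has an integral lift $h$ with $h^2=3\sign(Z)+2e(Z)$.
\end{thm}

\begin{cor}\label{cor:ac}
Let $Z_0$ be a closed smooth $4$-manifold with $b_1(Z_0)=0$ and $b^+(Z_0)$ even. Then
$Z=Z_0\#\CP^2\#\overline{\CP}{}^2$ admits an almost complex structure inducing its
orientation.
\end{cor}

\begin{proof}
We have $3\sign(Z)+2e(Z)=\sign(Z)+4(1+b^+(Z))\equiv\sign(Z_0)\pmod 8$. An integral lift
$h_0$ of $w_2(Z_0)$ satisfies $h_0^2\equiv\sign(Z_0)\pmod 8$. If $e_+$ and $e_-$ are the
generators of the two new summands, then $h_0+(2m+1)e_++(2m-1)e_-$ lifts $w_2(Z)$ and has
square $h_0^2+8m$. Choose $m$ so that Theorem~\ref{thm:wu} applies.
\end{proof}

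\section{Calculations: Proofs of Theorem~\ref{thm:lens}, Corollary~\ref{cor:knots}, and
Theorem~\ref{thm:torsion}}\label{sec:calculations}

Throughout this section we assume Theorem~\ref{thm:obstruction}.

\subsection{The family $L(n,1)$}
We begin with the two smallest cases of interest.

\begin{exmp}\label{exmp:small}
If $n$ is square-free, then the linking form of $L(n,1)$ vanishes on no nonzero subgroup,
so $K=0$ in Theorem~\ref{thm:obstruction}. For $n=15$, take $\alpha(\mu)=e^{2\pi i/3}$ and
$\beta(\mu)=e^{4\pi i/5}$. By Lemma~\ref{lem:lens}, the signatures of $\alpha$, $\beta$ and
$\alpha\beta$ are $\frac{17}3$, $\frac{31}5$ and $\frac{73}{15}$. The inequality of
Theorem~\ref{thm:obstruction} would read $7\le3$, so $L(15,1)$ does not split. For $n=6$
and nontrivial $\alpha$ and $\beta$, the signatures are $2$, $\frac53$ and $\frac23$, and
the inequality reads $3\le3$.
\end{exmp}

For multiples of $L(n,1)$ we do not know the subgroup $K$. We get around this by averaging
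over the available characters.

\begin{prop}\label{prop:lens}
Let $p<q$ be primes dividing $n$, where $n\neq6$. Then no nonzero multiple of $L(n,1)$ is
$(p,q)$-split.
\end{prop}

\begin{proof}
Suppose otherwise. Since the $(p,q)$-split classes form a subgroup, we may assume that the
connected sum $N$ of $a\ge1$ copies of $L(n,1)$, oriented as in Lemma~\ref{lem:lens}, is
$(p,q)$-split. Let $K\subset H_1(N;\Z)=(\Z/n)^a$ be the subgroup given by
Theorem~\ref{thm:obstruction}. Every $z\in K$ satisfies $\sum_jz_j^2\equiv0\pmod n$.

For $r\in\{p,q\}$, let $C_r$ be the group of characters of order dividing $r$ that are
trivial on $K$. This is the annihilator of the image of $K$ in $\F_r^a$. That image contains
no standard basis vector, because its elements satisfy $\sum_j z_j^2=0$. Therefore, for
each $j$, restriction to the $j$th summand maps $C_r$ onto the group of characters of
$L(n,1)$ of order dividing $r$. If $r=2$, then $\sum_jz_j=\sum_jz_j^2=0$ on the image of
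$K$, so $C_2$ contains the character which is nontrivial on every summand.

Let $\alpha\in C_p$ and $\beta\in C_q$ take the values $e^{2\pi ix_j}$ and $e^{2\pi iy_j}$
on the $j$th meridian. By Lemmas~\ref{lem:additive} and \ref{lem:lens}, the upper bound on
$\sigma(N,\alpha)+\sigma(N,\beta)-\sigma(N,\alpha\beta)$ in Theorem~\ref{thm:obstruction}
becomes
\begin{equation}\label{eq:lens}
n\sum_{j=1}^a\bigl(B(x_j)+B(y_j)-B(x_j+y_j)\bigr)\le\#\{j:x_j\neq0\}+\#\{j:y_j\neq0\}.
\end{equation}
The mean of $B$ over the subgroup of order $m$ in $\R/\Z$ is $\frac16(1-m^{-2})$.

First assume that $p$ is odd, and average \eqref{eq:lens} over $C_p\times C_q$. Then $x_j$,
$y_j$ and $x_j+y_j$ are uniformly distributed in the subgroups of orders $p$, $q$ and $pq$.
After dividing by $a$, we obtain
\[
\frac n6(1-p^{-2})(1-q^{-2})\le2-\frac1p-\frac1q.
\]
The left side is at least
$\frac16(p-\frac1p)(q-\frac1q)\ge\frac16\cdot\frac83\cdot\frac{24}5>2$, a contradiction.

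Now assume that $p=2$. Take $x_j=\frac12$ for all $j$ and average over $C_q$. The mean of
$B(\frac12+y_j)$ is $\frac13(1-(2q)^{-2})-\frac16(1-q^{-2})$, and we obtain
\[
\frac n4(1-q^{-2})\le2-\frac1q.
\]
For $q\ge5$, the left side is at least $\frac12(q-\frac1q)>2$. For $q=3$, the inequality
gives $n\le\frac{15}2$, so $n=6$, which we have excluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
The first statement follows from Proposition~\ref{prop:lens}, since a manifold which splits
is $(p,q)$-split. For the second, suppose that an integral linear combination of the given
lens spaces splits, and fix one pair $p<q$. All lens spaces in the family other than
$L(pq,1)$ are $(p,q)$-split, because their orders are not divisible by $pq$. Hence the term
involving $L(pq,1)$ is $(p,q)$-split, and its coefficient is zero by
Proposition~\ref{prop:lens}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
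Taking the double branched cover defines a homomorphism from the topological concordance
group to $\Thtop_\Q$. It sends $T_{2,pq}$ to $\pm L(pq,1)$, and it sends knots of prime
power determinant into the image of $\Psi$. Now apply Theorem~\ref{thm:lens}.
\end{proof}

\subsection{The family $M_{p,q}$}
Let $p<q$ be primes congruent to $1$ modulo $4$. Put $n=pq$ and $\zeta=e^{2\pi i/n}$, and
choose $m$ with $m^2\equiv-1\pmod n$. Let $L$ be the quotient of $S^3\subset\C^2$ by
$(z,w)\mapsto(\zeta z,\zeta^mw)$. The map $(z,w)\mapsto(w,\bar z)$ descends to an
orientation-reversing homeomorphism $f$ of $L$, which acts on $H_1(L;\Z)$ as multiplication
by $m$. It exchanges the two solid tori bounded by the Heegaard torus $\Sigma=\{|z|=|w|\}$,
and $f^2$ acts on $H_1(\Sigma;\Z)$ as $-1$. Let $c$ and $f(c)$ be the cores of the solid
tori.

Let $J$ be an invertible knot with exterior $E_J$. Replace the first solid torus by $E_J$ as
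in Lemma~\ref{lem:satellite}, using a gluing map $\varphi\colon\partial E_J\to\Sigma$.
Replace the second one by $-E_J$, using $f\circ\varphi$. Call the result $L_J$. Since $J$ is
invertible, $\varphi^{-1}f^2\varphi$ extends to an orientation-preserving homeomorphism of
$E_J$. Hence $f|_\Sigma$ extends to an orientation-reversing homeomorphism of $L_J$ which
exchanges the two knot exteriors. In particular, $L_J$ has order at most two in
$\Thtop_\Q$.

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
The twist knot $J_k$ with Seifert matrix
$\left(\begin{smallmatrix}1&1\\0&k\end{smallmatrix}\right)$, where $k\ge1$, is invertible.
The roots of its Alexander polynomial are $e^{\pm i\theta}$, where $0<\theta<\pi$ and
$4k\sin^2(\theta/2)=1$. Its signature function is $0$ on the open arc between the roots
which contains $1$, and it is constant of absolute value $2$ on the other open arc. Since
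$n\ge65$, there is an integer $k$ with
\[
\frac1{4\sin^2(2\pi/n)}<k<\frac1{4\sin^2(\pi/n)},
\]
and then $2\pi/n<\theta<4\pi/n$. Let $J$ be the connected sum of $r$ copies of $J_k$. Then
$\sigma_J(\zeta^{\pm1})=0$, while $\sigma_J$ takes a single value $\pm2r$ at all other
nontrivial $n$th roots of unity.

Let $\chi$ be a nontrivial character of $L_J$. The torus $\Sigma$ and both knot exteriors
are acyclic with coefficients in $\C_\chi$, so $\nu(L_J,\chi)=1$. By
Lemma~\ref{lem:satellite},
\[
\sigma(L_J,\chi)=\sigma(L,\chi)+\sigma_J(\chi(c))-\sigma_J(\chi(c)^m).
\]
Write the character sending $c$ to $\zeta$ as $\alpha\beta$, where $\alpha$ and $\beta$ have
orders $p$ and $q$. The last two terms cancel for $\alpha$ and for $\beta$, whereas for
$\alpha\beta$ they contribute $\mp2r$. Thus, for large $r$,
\[
|\sigma(L_J,\alpha\beta)-\sigma(L_J,\alpha)-\sigma(L_J,\beta)|>3.
\]
Fix such an $r$ and set $M_{p,q}=L_J$. As $n$ is square-free, the subgroup $K$ in
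Theorem~\ref{thm:obstruction} would have to be zero. Hence $M_{p,q}$ is not $(p,q)$-split.

Every other member of the family is $(p,q)$-split, so no sum of distinct members that
includes $M_{p,q}$ splits. These manifolds therefore generate a copy of $(\Z/2)^\infty$ in
the cokernel of $\Psi$. It meets the free abelian subgroup from Theorem~\ref{thm:lens}
trivially.
\end{proof}

\section{Signature bounds from flat connections}\label{sec:flat}

In this section, we prove Theorem~\ref{thm:flat}. It will follow from a statement about open
subsets of smooth manifolds.

\begin{thm}\label{thm:closed}
Let $Z$ be a closed almost complex $4$-manifold with $b_1(Z)=0$. Let $U\subset Z$ be a
connected open subset with finite cyclic fundamental group, and let $\chi$ be a character
of $Z$ which is nontrivial on $U$. Suppose that the intersection forms are positive definite
on finite-dimensional subspaces
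\[
P_0\subset H^2_c(U;\R)\qquad\text{and}\qquad P_1\subset H^2_c(U;\C_\chi),
\]
and that $\dim P_0=b^+(Z)$. Then $\dim_\C P_1\le b^+(Z)+1$.
\end{thm}

The idea of counting reducible connections goes back to Donaldson \cite{Don87} and, in this
setting, to \cite{FS87,Mat88,Rub88}. The idea of discarding a definite part of the
obstruction space without changing the zero set also appears in the work of Borisov and
Joyce \cite{BJ17}. We refer to \cite[Chapters 4 and 5]{DK90} for standard facts about spaces
of connections and determinant lines.

\subsection{The modified equation}
Fix a metric on $Z$ compatible with the almost complex structure, and write $\|\cdot\|$ for
the $L^2$ norm. Let $E=\C_\chi\oplus\C$, with its flat connection $A_0$, and let
$\g=\su(E)$. Choose a smooth loop $\gamma$ in $U$, based at $x_0$, which generates
$\pi_1(U)$. We identify $E_{x_0}$ with $\C^2$, so that $A_0$ has holonomy $\diag(\zeta,1)$
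around $\gamma$, where $\zeta\neq1$.

Let $\cA$ be the space of unitary $L^2_5$ connections on $E$ that induce the same connection
on $\det E$ as $A_0$. The curvature $F_A$ of any $A\in\cA$ takes values in $\g$, and
Chern--Weil theory gives
\begin{equation}\label{eq:energy}
\|F_A^+\|=\|F_A^-\|.
\end{equation}
Let $\cG$ be the group of $L^2_6$ gauge transformations of determinant one, and let $\cG_0$
be the subgroup of those equal to the identity at $x_0$. Then $\cB=\cA/\cG_0$ is a smooth
Hilbert manifold with an action of $\cG/\cG_0=SU(2)$. We only use the action of the circle
\[
T=\{\diag(t,t^{-1}):|t|=1\}.
\]
Write $\Omega^0$, $\Omega^1$ and $\Omega^+$ for the $\g$-valued $0$-forms, $1$-forms and
self-dual $2$-forms of class $L^2_6$, $L^2_5$ and $L^2_4$, respectively. The quotient
$\cV=\cA\times_{\cG_0}\Omega^+$ is a $T$-equivariant Hilbert bundle over $\cB$.

Let $\cR\subset\cB$ be the set of flat connections with holonomy $\diag(\zeta,1)$ around
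$\gamma$. Holonomy identifies $\cR$ with a closed subset of
$\operatorname{Hom}(\pi_1(Z),U(2))$, so $\cR$ is compact. It is preserved by $T$, which
acts by conjugation. The fixed set $\cR^T$ consists of the points with diagonal holonomy. It
contains $[A_0]$, and it is finite because $b_1(Z)=0$.

With the connection $A_0$, the bundle $\g$ is $\R\oplus\C_\chi$. Choose closed compactly
supported representatives for bases of $P_0$ and $P_1$. This realizes $P=P_0\oplus P_1$ as a
space of smooth $d_{A_0}$-closed $\g$-valued $2$-forms supported in $U$. The circle $T$ acts
on $P$ through parallel automorphisms of $E$, with weight $0$ on $P_0$ and weight $2$ on
$P_1$. The quadratic form $\|\omega^+\|^2-\|\omega^-\|^2$ is positive definite on $P$, so
there are constants $\theta<1$ and $\delta>0$ with
\begin{equation}\label{eq:gap}
\|\omega^-\|\le\theta\|\omega^+\|\quad\text{for all }\omega\in P,
\qquad(1+\delta)\theta<1-\delta .
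\end{equation}

If $[A]\in\cR$, then $A$ and $A_0$ have the same holonomy on $U$. Hence there is a unique
gauge transformation over $U$, equal to the identity at $x_0$, that takes $A_0$ to $A$. It
takes $\omega\in P$ to a $d_A$-closed form, which we denote by $\omega_A$. On compact
subsets of $U$ this gauge transformation depends continuously on $A$, and so
$([A],\omega)\mapsto\omega_A^+$ is a continuous $T$-equivariant bundle map
$\cR\times P\to\cV$. We approximate it by a smooth $T$-equivariant bundle map
$j\colon\cB\times P\to\cV$ satisfying
\begin{equation}\label{eq:approx}
\|j_A(\omega)-\omega_A^+\|\le\delta\|\omega^+\|
\qquad\text{for all }[A]\in\cR\text{ and }\omega\in P.
\end{equation}
Such a map exists near each point of $\cR$. Since \eqref{eq:approx} is a convex and
$T$-invariant condition, we may patch the local maps with a partition of unity and then
average over $T$.

Finally, let $h(A)\in\C$ be the upper right entry of the holonomy of $A$ around $\gamma$.
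This is a smooth function on $\cB$, and it is $T$-equivariant for the action of weight $2$
on $\C$. We study the equivariant section
\[
s([A],\omega)=\bigl(F_A^+-j_A(\omega),\,h(A)\bigr)
\]
of $\cV\oplus\C$ over $\cB\times P$. It vanishes on $\cR\times\{0\}$, which we identify with
$\cR$.

\subsection{Solutions near the flat connections}
The positivity of $P$ enters through the following lemma.

\begin{lem}\label{lem:positive}
Let $[A]\in\cR$ and $\omega\in P$. Suppose that a $\g$-valued $2$-form $f$ satisfies
\[
\|f^+\|=\|f^-\|,\qquad\|f^+-\omega_A^+\|\le\delta\|\omega^+\|,\qquad
\int_Z\langle f\wedge\omega_A\rangle=0.
\]
Then $\omega=0$ and $f=0$.
\end{lem}

\begin{proof}
We have $\|f^-\|=\|f^+\|\le(1+\delta)\|\omega^+\|$, and therefore
\[
0=\langle f^+,\omega_A^+\rangle_{L^2}-\langle f^-,\omega_A^-\rangle_{L^2}
\ge\bigl((1-\delta)-(1+\delta)\theta\bigr)\|\omega^+\|^2 .
\]
By \eqref{eq:gap}, this forces $\omega=0$, and then $f=0$.
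\end{proof}

The finiteness of $\pi_1(U)$ allows us to verify the third condition for limits of rescaled
curvatures.

\begin{lem}\label{lem:periods}
Let $[A]\in\cR$, with $A$ smooth. Suppose that $A_i\to A$ in $\cA$, that $\varepsilon_i$ are
positive numbers tending to zero, and that $F_{A_i}/\varepsilon_i$ converges uniformly to a
$C^1$ form $f$ with $d_Af=0$. Then $\int_Z\langle f\wedge\omega_A\rangle=0$ for all
$\omega\in P$.
\end{lem}

\begin{proof}
Let $v\colon[0,1]^2\to U$ be a smooth map sending the boundary of the square to $x_0$. Let
$\tau_i(r,t)$ be the parallel transport of $A_i$ along the path $v(r,\cdot)$ from time $0$
to time $t$, and put $g_i(r)=\tau_i(r,1)$. The usual formula for the variation of holonomy
gives
\[
g_i(r)^{-1}g_i'(r)=\pm\int_0^1\tau_i^{-1}F_{A_i}(\partial_rv,\partial_tv)\,\tau_i\,dt
=:\varepsilon_ib_i(r).
\]
The functions $b_i$ converge uniformly to the function $b$ defined by the same integral,
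with $f$ in place of the curvature and with the parallel transport of $A$. Since
$g_i(0)=g_i(1)=1$, we have $0=\varepsilon_i\int_0^1b_i+O(\varepsilon_i^2)$. Hence
$\int_0^1b=0$.

On the universal cover $\widetilde U$ of $U$, the connection $A$ is trivial, and $f$ lifts
to a closed $\su(2)$-valued form $\tilde f$. Up to sign, $\int_0^1b$ is the integral of
$\tilde f$ over the sphere obtained by lifting $v$. By the Hurewicz theorem, all periods of
$\tilde f$ vanish, so $\tilde f$ is exact. The cover is finite, so the lift of $\omega_A$ is
closed and compactly supported. The lemma now follows from Stokes' theorem.
\end{proof}

\begin{prop}\label{prop:isolated}
The section $s$ has no zeros other than $\cR$ in some neighborhood of $\cR$.
\end{prop}

\begin{proof}
Suppose not. By compactness, there are zeros $([A_i],\omega_i)\notin\cR$ converging to a
point $([A],0)$ of $\cR$. Choose representatives such that $A$ is smooth and $A_i\to A$ in
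$\cA$. By \eqref{eq:approx}, there is a constant $c>0$ such that
$\|j_{A_i}(\omega)\|\ge c\|\omega^+\|$ for all $\omega\in P$ and all large $i$.

Assume first that $A_i$ is flat for infinitely many $i$. For large such $i$, we get
$\omega_i=0$. The holonomy of $A_i$ around $\gamma$ is diagonal because $h(A_i)=0$, its
order divides $|\pi_1(U)|$, and it converges to $\diag(\zeta,1)$. It is therefore eventually
equal to $\diag(\zeta,1)$, so that $[A_i]\in\cR$. This is a contradiction.

We may thus assume that $\varepsilon_i=\|F_{A_i}\|>0$ for all $i$. Put
$f_i=F_{A_i}/\varepsilon_i$. Then $f_i^+=j_{A_i}(\omega_i/\varepsilon_i)$, so
$\omega_i/\varepsilon_i$ is bounded in $P$. After passing to a subsequence, it converges to
some $\omega\in P$, and $f_i^+\to j_A(\omega)$ in $L^2_4$. The Bianchi identity gives
$d_{A_i}f_i^-=-d_{A_i}f_i^+$. The operator $d_A$ has injective symbol on anti-self-dual
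forms and $A_i\to A$ in $L^2_5$, so for large $i$ there is a uniform estimate
\[
\|f_i^-\|_{L^2_4}\le C\bigl(\|d_{A_i}f_i^-\|_{L^2_3}+\|f_i^-\|\bigr).
\]
Hence $f_i$ is bounded in $L^2_4$. A subsequence converges in $L^2_3\subset C^0$ to a form
$f\in L^2_4\subset C^1$ with $d_Af=0$ and $\|f\|=1$. We have $f^+=j_A(\omega)$, and
$\|f^+\|=\|f^-\|$ by \eqref{eq:energy}. In view of \eqref{eq:approx} and
Lemma~\ref{lem:periods}, we can apply Lemma~\ref{lem:positive}. It gives $f=0$, a
contradiction.
\end{proof}

\subsection{The linearization and its orientation}
Let $\Omega^0_0\subset\Omega^0$ consist of the sections vanishing at $x_0$. At a point
$[A]\in\cR$, the kernel and cokernel of the linearization $Ds$ are the cohomology groups in
degrees one and two of the complex
\begin{equation}\label{eq:complex}
\Omega^0_0\xrightarrow{\ (d_A,0)\ }\Omega^1\oplus P
\xrightarrow{\ (a,\omega)\,\mapsto\,(d_A^+a-j_A(\omega),\,dh(a))\ }\Omega^+\oplus\C .
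\end{equation}
The first map is injective. This complex differs from the anti-self-duality complex
$\Omega^0\to\Omega^1\to\Omega^+$ only by the finite-dimensional spaces
$\Omega^0/\Omega^0_0=\su(2)$, $P$ and $\C$. Thus $Ds$ is Fredholm. Writing
$D_A=d_A^*\oplus d_A^+$, the associated exact sequences give an isomorphism of real line
bundles over $\cR$,
\begin{equation}\label{eq:det}
\det Ds\cong\det D_A\otimes\det\su(2)\otimes\det P\otimes(\det\C)^* .
\end{equation}

Now let $[A]\in\cR^T$. Then $\g=\R\oplus L$, where $\R$ is spanned by the parallel section
with value $\diag(i,-i)$ at $x_0$, and $L$ is a flat complex line bundle on which $T$ acts
with weight $2$. Accordingly, \eqref{eq:complex} is the sum of a real complex of weight $0$
and a complex of complex vector spaces of weight $2$. Put
\[
k=\dim_\C P_1-b^+(Z)-1.
\]

\begin{lem}\label{lem:fixed}
At each point of $\cR^T$, the following hold.
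\begin{enumerate}
\item The weight $0$ part of \eqref{eq:complex} is acyclic. It is homotopic, through acyclic
complexes, to a complex which does not depend on the point.
\item The weight $2$ part of $Ds$ has complex index $k$.
\end{enumerate}
\end{lem}

\begin{proof}
On the summand $\R$, the operator $D_A$ has index $-1-b^+(Z)$. By the index theorem, this is
also its complex index on $L$, since $c_1(L)$ is torsion. In weight $2$, the three
finite-dimensional spaces contribute $1+\dim_\C P_1-1$, which proves (2).

In weight $0$ they contribute $1+\dim P_0$, so the index is zero. For $\omega\in P_0$, the
form $\omega_A$ is the real form $\omega$ itself. Consider the maps
\[
(a,\omega)\longmapsto d^+a-(1-t)j_A(\omega)-t\omega^+,\qquad 0\le t\le1,
\]
on pairs consisting of a real $1$-form and an element of $P_0$. If $(a,\omega)$ is in the
kernel, then $f=da$ satisfies the hypotheses of Lemma~\ref{lem:positive}, by Stokes' theorem
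and \eqref{eq:approx}. Hence $\omega=0$ and $da=0$, and $a$ is exact because $b_1(Z)=0$. So
the corresponding complex is acyclic for every $t$. At $t=1$ it does not depend on $A$.
\end{proof}

Lemma~\ref{lem:fixed} gives $\det Ds$ a \emph{local orientation} at each point of $\cR^T$.
It is the product of the canonical trivialization in weight $0$ and the complex orientation
in weight $2$. The next lemma is Donaldson's orientation argument \cite{Don87}. We include
it since $H_1(Z;\Z)$ may have $2$-torsion, in which case a count modulo $2$ would not
suffice.

\begin{lem}\label{lem:orientation}
The line bundle $\det Ds$ over $\cR$ has an orientation that agrees with the local
orientation at every point of $\cR^T$.
\end{lem}

\begin{proof}
The almost complex structure $J$ identifies $\Lambda^1$ with $\Lambda^{0,1}$, and
$\R\oplus\Lambda^+$ with $\C\oplus\Lambda^{0,2}$. When these identifications are suitably
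normalized, $D_A$ has the same principal symbol as the $J$-linear operator
$D_A'=\bar\partial_A^*\oplus\bar\partial_A$ on forms with values in $\g\otimes\C$. The
straight line from $D_A$ to $D_A'$ is a gauge-equivariant path of elliptic operators. It
transports the complex orientation of $\det D_A'$ to an orientation of $\det D_A$ over all
of $\cB$. We orient the three constant factors in \eqref{eq:det} arbitrarily in weight $0$,
and by their complex structures in weight $2$. This orients $\det Ds$ over $\cR$.

At a fixed point, the isomorphism \eqref{eq:det} and the path of operators respect the
weight decomposition. So the sign comparing this orientation with the local one is a product
of two signs. The sign in weight $0$ does not depend on the fixed point, by
Lemma~\ref{lem:fixed}(1). In weight $2$, the exact sequences defining \eqref{eq:det} and the
whole path of operators are linear for the complex structure $I$ of $L$. The sign is
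therefore the one comparing the orientations that $I$ and $J$ induce on the determinant line
of $D_A'$ with coefficients in $L\otimes_\R\C=L\oplus\bar L$. We have $I=J$ on the first
summand and $I=-J$ on the second. Hence the sign is $(-1)^m$, where $m$ is the complex index
of $\bar\partial^*\oplus\bar\partial$ with coefficients in $\bar L$. As $c_1(L)$ is torsion,
$m$ does not depend on the fixed point either. Reversing the global orientation if necessary
completes the proof.
\end{proof}

We are now able to prove Theorem~\ref{thm:closed}.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We must show that $k\le0$. By Proposition~\ref{prop:isolated}, there is a $T$-invariant open
neighborhood $\mathcal N$ of $\cR$ in $\cB\times P$ in which the zero set of $s$ is $\cR$.
Choose a finite-dimensional $T$-invariant space $\Xi$ of smooth sections of $\cV\oplus\C$
over $\mathcal N$ whose values span $\coker Ds$ at every point of $\cR$. To find one, choose
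finitely many sections with this spanning property by compactness, and replace them by
finitely many of their Fourier components with respect to $T$.

By the implicit function theorem, an invariant neighborhood $Y$ of $\cR\times\{0\}$ in
\[
\{(x,\xi)\in\mathcal N\times\Xi:s(x)=\xi(x)\}
\]
is a smooth finite-dimensional $T$-manifold, possibly noncompact and disconnected. The
projection $\pi\colon Y\to\Xi$ is equivariant, and $\pi^{-1}(0)=\cR$. At $x\in\cR$ there is
an exact sequence
\begin{equation}\label{eq:reduction}
0\longrightarrow\ker Ds\longrightarrow T_xY\xrightarrow{\ d\pi\ }\Xi
\longrightarrow\coker Ds\longrightarrow0 .
\end{equation}
Write $\Xi=\Xi^T\oplus\Xi'$, where $\Xi'$ is given the complex structure for which its
weights are positive, and orient $\Xi^T$. Then Lemma~\ref{lem:orientation} and
\eqref{eq:reduction} orient $Y$ along $\cR$. After shrinking $Y$, this orientation extends
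over $Y$. After shrinking once more, to a relatively compact invariant neighborhood of $\cR$,
the preimage under $\pi$ of a small closed ball about $0$ is compact.

Let $\tau$ be the product of a Thom form on $\Xi^T$ and a $T$-equivariant Thom form on
$\Xi'$, both with small support. Then $\pi^*\tau$ is a compactly supported closed
equivariant form, and
\[
\int_Y\pi^*\tau\in H_T^*(\mathrm{pt};\R)=\R[u],
\]
where $u$ is the Euler class of the representation of weight $1$. We compute this integral
with the localization formula \cite{AB84}, \cite[Chapter 7]{BGV92}, which applies equally to
compactly supported forms. It expresses the integral as that of $\pi^*\tau$ over $Y^T$,
divided by the equivariant Euler class of the normal bundle.

By Lemma~\ref{lem:fixed}(1) and \eqref{eq:reduction}, the map $\pi\colon Y^T\to\Xi^T$ is a
local diffeomorphism at each point $x$ of its zero set $\cR^T$. So if the support of $\tau$
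is small enough, only small discs about these points contribute. Orient the disc at $x$ by
$\pi$, and orient its normal space $N_x$ by the complex structure with positive weights. By
Lemma~\ref{lem:orientation}, the product of these is the orientation of $Y$. The
contribution of $x$ is thus the quotient of equivariant Euler classes $e_T(\Xi')/e_T(N_x)$.
By \eqref{eq:reduction} and Lemma~\ref{lem:fixed}(2), the virtual representation $N_x-\Xi'$
is $k$ times the representation of weight $2$. We conclude that
\[
\int_Y\pi^*\tau=|\cR^T|\,(2u)^{-k}.
\]
The left side is a polynomial in $u$ and $\cR^T$ is nonempty, so $k\le0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}
It remains to pass from topological to smooth manifolds.

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
There is nothing to prove if $\chi$ is trivial on $M$, so assume that it is not. The kernel
of $\chi\colon\pi_1(W)\to U(1)$ has finite index, and hence is finitely generated. Perform
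surgery on interior loops of $-W$ representing a set of generators. We obtain a manifold $X$
with $\partial X=-M$ and finite cyclic fundamental group, over which $\chi|_M$ extends. Thus
$\chi$ extends over $Z=W\cup_MX$.

The manifold $Z$ is obtained from the double of $W$ by surgery. It is therefore
null-bordant, and its Kirby--Siebenmann invariant vanishes. By Theorem~\ref{thm:smoothing}
and Corollary~\ref{cor:ac}, we may assume that $Z$ is smooth and almost complex, after
replacing $X$ by its connected sum with copies of $S^2\times S^2$, $\CP^2$ and
$\overline{\CP}{}^2$. We do not need $M$ to be a smooth submanifold of $Z$.

We have $b_1(Z)=0$. Moreover $b^+(Z)=b^+(X)$, since $M$ is a rational homology sphere and
$b^+(W)=0$. Let $U$ be the interior of $X$. Its compactly supported de Rham cohomology is
$H^*(X,\partial X)$, with either system of coefficients and compatibly with intersection
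forms. So Theorem~\ref{thm:closed} gives
\begin{equation}\label{eq:bplus}
b^+(X;\chi)\le b^+(X)+1.
\end{equation}

Let $\eta=\dim H_1(M;\C_\chi)$. With coefficients in $\C_\chi$, we have $H_0(M)=H_0(X)=0$,
and $H_1(X)=0$ because $\pi_1(X)$ is finite. It follows that $H_1(X,M)=0$, and by duality
$H_3(X)=H_3(X,M)=0$. Hence $H_2(X)$ has dimension $e(X)$. The radical of its intersection
form is the isomorphic image of $H_2(M)$, which has dimension $\eta$. Together with the
corresponding untwisted computation, this shows that
\[
2b^+(X;\chi)=e(X)-\eta+\sign_\chi(X),\qquad 2b^+(X)=e(X)-1+\sign(X).
\]
Now \eqref{eq:bplus} reads
\[
-\sigma(M,\chi)=\sign_\chi(X)-\sign(X)\le\eta+1=\nu(M,\chi).
\]
If $W$ is a rational homology ball, then the same argument applies to $-W$.
\end{proof}

\section{Obstructing splittings with prime power characters}\label{sec:primepower}

A character of $N$ usually has many extensions over a rational homology ball, and most of
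them may have large twisted homology. In this section, we show that at least one extension
does not. We then use it to prove Theorems~\ref{thm:primepower} and \ref{thm:obstruction}.

\subsection{A determinant in a group ring}
The following lemma refines the reduction modulo $p$ used by Casson and Gordon \cite{CG86},
which covers the case where $|H_1(W,Y;\Z)|$ is prime to $p$. The identity \eqref{eq:norm} in
its proof is a group ring analogue of the description of the socle of a complete
intersection by a determinant \cite{SS75}.

\begin{lem}\label{lem:determinant}
Let $Y\subset W$ be finite connected CW complexes such that $H_1(W,Y;\Z)$ is finite, and let
$\alpha$ be a nontrivial $p$-character of $W$. Then there is a $p$-character $\psi$ of $W$,
trivial on $Y$, such that $H_1(W,Y;\C_{\alpha\psi})=0$.
\end{lem}

\begin{proof}
After collapsing a forest, we may assume that all $0$-cells lie in $Y$. Let $g$ be the
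number of $1$-cells outside $Y$, and put $H=H_1(W;\Z)$. The relative boundary map from
$2$-chains to $1$-chains is given by a matrix over $\Z[H]$. For a character $\varphi$ of
$W$, we have $H_1(W,Y;\C_\varphi)=0$ if and only if $\varphi(D)\neq0$ for some $g\times g$
minor $D$ of this matrix.

Let $G$ be the $p$-primary part of $H_1(W,Y;\Z)$, regarded as a quotient of $H$. The
greatest common divisor of the augmentations of the minors is $|H_1(W,Y;\Z)|$. So some minor
$D$ has augmentation $m|G|$ with $p\nmid m$. Let $\bar D$ be its image in $\Z[G]$.

If $\psi$ is a nontrivial character of $G$, then $H_0(Y;\C_\psi)=\C$ and $H_0(W;\C_\psi)=0$.
Hence $H_1(W,Y;\C_\psi)\neq0$, and therefore $\psi(\bar D)=0$. As this holds for all
nontrivial characters of $G$, we have
\begin{equation}\label{eq:norm}
\bar D=m\sum_{x\in G}x .
\end{equation}
In particular, $\bar D$ is nonzero modulo $p$.

Let $R\subset\C$ be the ring generated by the values of $\alpha$. Let $D_\alpha\in R[G]$ be
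the image of $D$ under the ring homomorphism sending $x\in H$ to $\alpha(x)\bar x$. There is
a ring homomorphism $R\to\F_p$ sending all values of $\alpha$ to $1$, and it takes
$D_\alpha$ to the reduction of $\bar D$. Thus $D_\alpha$ is a nonzero element of $\C[G]$,
and some character $\psi$ of $G$ satisfies $(\alpha\psi)(D)=\psi(D_\alpha)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primepower}]
If $\alpha$ is trivial, take $\tilde\alpha$ to be trivial. Otherwise, let
$N^\circ\subset\partial W$ be the punctured copy of $N$. The pair $(W,N^\circ)$ has the
homotopy type of a finite CW pair. The $p$-primary component of any extension of $\alpha$ is
again an extension of $\alpha$. So Lemma~\ref{lem:determinant} gives a $p$-character
$\tilde\alpha$ of $W$ which extends $\alpha$ and satisfies
$H_1(W,N^\circ;\C_{\tilde\alpha})=0$.

For the rest of the proof, homology has coefficients in $\C_{\tilde\alpha}$. Put
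$d=\dim H_1(W)$ and $\eta=\dim H_1(\partial W)$. Since $H_1(N)\cong H_1(N^\circ)$ surjects
onto $H_1(W)$, we have $d+1\le\nu(N,\alpha)$. The map $H_1(\partial W)\to H_1(W)$ is also
surjective, and $H_0(\partial W)=0$. Hence $H_1(W,\partial W)=0$, and $H_3(W)=0$ by duality.
As $e(W)=1$ and $H_0(W)=0$, both $H_2(W)$ and $H_2(W,\partial W)$ have dimension $d+1$. The
exact sequence
\[
H_2(W)\longrightarrow H_2(W,\partial W)\longrightarrow H_1(\partial W)
\longrightarrow H_1(W)\longrightarrow0
\]
now shows that the twisted intersection form has rank $(d+1)-(\eta-d)$. Since $\sign(W)=0$,
this rank is an upper bound for $|\sigma(\partial W,\tilde\alpha)|$. Therefore
\[
|\sigma(\partial W,\tilde\alpha)|+\nu(\partial W,\tilde\alpha)
\le(2d+1-\eta)+(\eta+1)\le2\nu(N,\alpha).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:obstruction}}
We can now put the two estimates together.

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
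By assumption, there is a topological rational homology ball $W$ with
\[
\partial W=N\#-M_1\#-M_2,
\]
where $q\nmid|H_1(M_1;\Z)|$ and $p\nmid|H_1(M_2;\Z)|$. Let $K$ be the kernel of
$H_1(N;\Z)\to H_1(W;\Z)$. The linking form of $N$ vanishes on $K$ by
Lemma~\ref{lem:isotropic}. Since $U(1)$ is divisible, every character of $N$ which is
trivial on $K$ extends over $W$.

Let $\alpha$ and $\beta$ be as in the statement, and let $\tilde\alpha$ and $\tilde\beta$ be
the extensions given by Theorem~\ref{thm:primepower}. The $p$-character $\tilde\alpha$ is
trivial on $M_2$, and the $q$-character $\tilde\beta$ is trivial on $M_1$. So their product
restricts to $\tilde\alpha$ on $M_1$ and to $\tilde\beta$ on $M_2$. Put
\[
\sigma_1=\sigma(M_1,\tilde\alpha),\quad\nu_1=\nu(M_1,\tilde\alpha),\quad
\sigma_2=\sigma(M_2,\tilde\beta),\quad\nu_2=\nu(M_2,\tilde\beta).
\]
By Lemma~\ref{lem:additive}, the conclusions of Theorem~\ref{thm:primepower} for
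$\tilde\alpha$ and $\tilde\beta$, and of Theorem~\ref{thm:flat} for
$\tilde\alpha\tilde\beta$, take the form
\begin{align*}
|\sigma(N,\alpha)-\sigma_1|&\le\nu(N,\alpha)-\nu_1,\\
|\sigma(N,\beta)-\sigma_2|&\le\nu(N,\beta)-\nu_2,\\
|\sigma(N,\alpha\beta)-\sigma_1-\sigma_2|&\le\nu(N,\alpha\beta)+\nu_1+\nu_2 .
\end{align*}
Adding these and applying the triangle inequality eliminates $\sigma_1$, $\sigma_2$, $\nu_1$
and $\nu_2$, and gives the desired bound.
\end{proof}

\begin{thebibliography}{BGV92}

\bibitem[AB84]{AB84}
M.~F. Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology
\textbf{23} (1984), 1--28.

\bibitem[ACP20]{ACP20}
P.~Aceto, D.~Celoria, and J.~Park, \emph{Rational cobordisms and integral homology}, Compos.
Math. \textbf{156} (2020), 1825--1845.

\bibitem[AGL18]{AGL18}
P.~Aceto, M.~Golla, and A.~G. Lecuona, \emph{Handle decompositions of rational homology
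balls and Casson--Gordon invariants}, Proc. Amer. Math. Soc. \textbf{146} (2018),
4059--4072.

\bibitem[BGV92]{BGV92}
N.~Berline, E.~Getzler, and M.~Vergne, \emph{Heat kernels and Dirac operators}, Grundlehren
Math. Wiss., vol.~298, Springer, 1992.

\bibitem[BJ17]{BJ17}
D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on
Calabi--Yau four-folds}, Geom. Topol. \textbf{21} (2017), 3231--3311.

\bibitem[CG78]{CG78}
A.~J. Casson and C.~McA. Gordon, \emph{On slice knots in dimension three}, Algebraic and
geometric topology, Part 2, Proc. Sympos. Pure Math., vol.~32, Amer. Math. Soc., 1978,
pp.~39--53.

\bibitem[CG86]{CG86}
A.~J. Casson and C.~McA. Gordon, \emph{Cobordism of classical knots}, \`A la recherche de la
topologie perdue, Progr. Math., vol.~62, Birkh\"auser, 1986, pp.~181--199.

\bibitem[DK90]{DK90}
S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford
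University Press, 1990.

\bibitem[Don87]{Don87}
S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold
topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[FQ90]{FQ90}
M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton Mathematical
Series, vol.~39, Princeton University Press, 1990.

\bibitem[FS87]{FS87}
R.~Fintushel and R.~J. Stern, \emph{Rational homology cobordisms of spherical space forms},
Topology \textbf{26} (1987), 385--393.

\bibitem[GL11]{GL11}
P.~M. Gilmer and C.~Livingston, \emph{The nonorientable $4$-genus of knots}, J. Lond. Math.
Soc. (2) \textbf{84} (2011), 559--577.

\bibitem[GS99]{GS99}
R.~E. Gompf and A.~I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Graduate Studies in
Mathematics, vol.~20, Amer. Math. Soc., 1999.

\bibitem[KL14]{KL14}
S.-G. Kim and C.~Livingston, \emph{Nonsplittability of the rational homology cobordism group
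of $3$-manifolds}, Pacific J. Math. \textbf{271} (2014), 183--211.

\bibitem[Lit84]{Lit84}
R.~A. Litherland, \emph{Cobordism of satellite knots}, Four-manifold theory, Contemp. Math.,
vol.~35, Amer. Math. Soc., 1984, pp.~327--362.

\bibitem[Mat88]{Mat88}
G.~Mati\'c, \emph{$SO(3)$-connections and rational homology cobordisms}, J. Differential
Geom. \textbf{28} (1988), 277--307.

\bibitem[Rub88]{Rub88}
D.~Ruberman, \emph{Rational homology cobordisms of rational space forms}, Topology
\textbf{27} (1988), 401--414.

\bibitem[SS75]{SS75}
G.~Scheja and U.~Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten},
J. Reine Angew. Math. \textbf{278/279} (1975), 174--190.

\end{thebibliography}
\end{document}
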